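\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{property}{Property}

\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Convex discrepancy in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract}: We determine how fast an empirical measure converges uniformly over the convex subsets of $\R^3$, the one dimension in which the order was unknown. For $N$ independent points from a uniform, Gaussian or other log-concave law, the largest discrepancy has exact order $N^{-1/2}(\log N)^{3/4}$. Earlier bounds placed the exponent of the logarithm between $1/2$ (Dudley, 1982) and $1$. The proof replaces each convex set by its distance function, which is also the zero-thresholding function of a test of membership in that set. These functions lie in an ellipsoid, and their distances control the volumes of symmetric differences. The same method gives the order $N^{-1/2}(\log N)^{1/2}$ for convex functions of four variables. It also shows that bounded or Lipschitz convex least squares misses the minimax rate in dimension four, the last undecided case.
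\end{quote}

\section{Introduction}
\label{sct:intro}

Consider independent points $X_1,\ldots,X_N$ in $\R^d$ with law $P$, density $p$ and empirical measure $P_N$. Their convex, or isotropic, discrepancy is
\begin{equation}\label{eq:DN}
D_N=\sup_{K}|P_N(K)-P(K)|,
\end{equation}
where $K$ ranges over the compact convex sets. Allowing all convex sets gives the same value. This statistic is an affine invariant version of the Kolmogorov--Smirnov statistic. It is a classical measure of uniformity in discrepancy theory, and it is used to bound the risk of shape constrained estimators. We ask for its order of magnitude.

Let $P$ be uniform on a cube. When $d\le 2$, the central limit theorem holds uniformly over convex sets \citep{Bolthausen78} and $D_N$ has order $N^{-1/2}$. When $d\ge 4$, the order is $N^{-2/(d+1)}$: the lower bound is due to \citet{Schmidt75}, and upper bounds free of logarithms can be found in \citet{KDR19} and \citet{Han21}. Dimension three is critical. \citet{Stute77} obtained the upper bound $N^{-1/2}(\log N)^{3/2}$, and chaining with the entropy estimate of \citet{Bronshtein76} lowers the exponent to~$1$. \citet{Dudley82} proved that a logarithm is needed. The best bounds that we know of are therefore
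\begin{equation}\label{eq:gap}
(\log N)^{1/2-o(1)}\le \sqrt N\,\E D_N\le C\log N .
\end{equation}
Dudley's lower bound also covers the lower layers of the plane. For that class the exponent was soon found to be $3/4$ \citep{Shor86,RT88,LS89}. Those proofs use the fact that a monotone curve is a rotated Lipschitz graph. The corresponding property of a surface would be bounded curvature, and convex surfaces do not have it.

A similar gap occurs in the regression of a convex function on $[0,1]^d$ under a uniform bound, with or without a Lipschitz bound. The minimax squared error has order $N^{-4/(d+4)}$. Least squares attains it when $d\le3$ \citep{BGS15,HW16} and fails to attain it when $d\ge5$ \citep{KGGS24}. When $d=4$, the known bounds on its risk are $N^{-1/2}$ from below and $N^{-1/2}\log N$ from above, which leaves its optimality undecided.

Our main tool is the distance function of a convex set, which has a counterpart in testing. \citet{SGD17} test an affine hypothesis by penalizing departures from it, and show that the whole test is described by one function of the data. This \emph{zero-thresholding function} is the smallest penalty at which the estimate satisfies the hypothesis. The distance to a convex set can be written as such a function, and we use it as a coordinate system on the class. In these coordinates the missing curvature bound holds, and edges and vertices need no special treatment. We deduce that the right exponent in~\eqref{eq:gap} is $3/4$, and that the risk of least squares in dimension four has order $N^{-1/2}(\log N)^{1/2}$.

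Section~\ref{subsct:example} explains the idea on a triangle, and Section~\ref{subsct:general} gives the general encoding. Sections~\ref{subsct:combine} and~\ref{subsct:lower} derive matching upper and lower bounds for a Gaussian multiplier process. Section~\ref{sct:sets} states the result for convex sets and relates it to earlier work. Section~\ref{sct:functions} treats convex functions and least squares. Section~\ref{sct:discussion} lists what remains open. The appendices contain the proofs.

\section{Zero-thresholding functions of convex hypotheses}
\label{sct:ztf}

We write $|A|$ for the volume of $A$, $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_r$ for the Lebesgue $L^r$ norm. The positive constants $c$ and $C$ may change from line to line, and are universal unless they carry a parameter as a subscript. Every supremum below is almost surely equal to a supremum over a fixed countable subclass, hence is measurable.

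\subsection{A planar example}
\label{subsct:example}

Let $y$ be an observation with mean $\beta$, and let the null hypothesis be $\beta\in K$ for a nonempty compact convex set $K$. Penalizing the distance to $K$ gives the estimator
\begin{equation}\label{eq:estimator}
\hat\beta_\lambda(y)=\argmin_{\beta}\ \tfrac12\|y-\beta\|^2+\lambda\dist(\beta,K).
\end{equation}
As $\lambda$ grows, the estimate moves at unit speed from $y$ to the nearest point of $K$. It reaches $K$ at $\lambda=\lambda_K(y):=\dist(y,K)$.

Compare the segment $K'=[-1,1]\times\{0\}$ with the thin triangle $K$ that has base $K'$ and apex $(0,t)$. Their symmetric difference has area $t$. Their support functions are $|w_1|$ and $\max(|w_1|,tw_2)$. These functions have kinks, and their $L^1$ distance on the unit circle is only of order $t^2$. Now take data $y=(y_1,2)$ on a line at a fixed distance. Both $\lambda_K$ and $\lambda_{K'}$ have Lipschitz derivatives along this line, and
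$$
\int_{-1}^1\{\lambda_{K'}(y_1,2)-\lambda_K(y_1,2)\}\,dy_1\ \ge\ \int_{-1}^1t(1-|y_1|)\,dy_1=t .
$$
The functions $\lambda_K$ are thus smoother than the sets, and they still see the whole area between them.

\subsection{General encoding}
\label{subsct:general}

\begin{definition}\label{def:ztf}
The \emph{zero-thresholding function} of a nonempty compact convex set $K\subset\R^d$ is $\lambda_K(y)=\inf\{\lambda\ge0:\hat\beta_\lambda(y)\in K\}$, with $\hat\beta_\lambda$ given by~\eqref{eq:estimator}.
\end{definition}

If $K$ is replaced by an affine subspace, then \eqref{eq:estimator} becomes the affine group lasso of \citet{SGD17} with identity design and orthonormal constraints. Let $\Pi_K$ be the projection on $K$, and put $\nu_K(y)=(y-\Pi_Ky)/\|y-\Pi_Ky\|$ for $y\notin K$.

\begin{property}\label{prop:path}
We have $\lambda_K(y)=\dist(y,K)$. For $y\notin K$, the regularization path is $\hat\beta_\lambda(y)=\Pi_Ky+(\lambda_K(y)-\lambda)_+\,\nu_K(y)$.
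\end{property}

Indeed, if $t=\dist(y,K)$ and $s=\dist(\beta,K)$, the objective is at least $(t-s)^2/2+\lambda s$. Equality holds at $\beta=\Pi_Ky+s\nu_K(y)$, and the best $s\ge0$ is $(t-\lambda)_+$.

Convex functions are encoded by using them as penalties. For $1\le L\le\infty$, let $\cF_L$ be the class of convex functions $f:[0,1]^4\to[-1,1]$ that are $L$-Lipschitz, where $L=\infty$ imposes no Lipschitz condition. Each $f\in\cF_1$ has the convex $1$-Lipschitz extension $\bar f(x)=\min_{z\in[0,1]^4}\{f(z)+\|x-z\|\}$. We represent $f$ by the value of the penalized problem,
\begin{equation}\label{eq:moreau}
u_f(y)=\min_{\beta\in\R^4}\ \tfrac12\|y-\beta\|^2+\bar f(\beta),
\end{equation}
which is the envelope of \citet{Moreau65}.

We handle the two cases together with an index $r\in\{1,2\}$. Let $\cG_1$ be the class of indicators of nonempty compact convex subsets of $[0,1]^3$, and let $\cG_2=\cF_1$. Members of $\cG_r$ are set to zero outside the unit cube of $\R^{r+2}$. In both classes $\|g-g'\|_2^2=\|g-g'\|_r^r$.

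\begin{proposition}\label{prop:embedding}
Let $\Gamma$ be the boundary of $[-1,2]^3$ with its surface measure. For nonempty compact convex $K,K'\subset[0,1]^3$ and for $f,f'\in\cF_1$,
\begin{equation}\label{eq:domination}
|K\triangle K'|\le 64\int_\Gamma|\lambda_K-\lambda_{K'}|
\quad\text{and}\quad
\|f-f'\|_2^2\le\int_{[-1,2]^4}(u_f-u_{f'})^2 .
\end{equation}
Moreover, for $r\in\{1,2\}$ there is a map $\theta:\cG_r\to\ell^2$ such that
\begin{equation}\label{eq:ellipsoid}
\sum_{l\ge1}l^{2/r}\theta_l(g)^2\le1
\quad\text{and}\quad
\|g-g'\|_r\le C\|\theta(g)-\theta(g')\| .
\end{equation}
\end{proposition}

Each class is therefore a Lipschitz image of a subset of an ellipsoid.

\subsection{Combining scales}
\label{subsct:combine}

We use the entropy bounds of \citet{Bronshtein76} in the following form \citep[Corollaries 2.7.9 and 2.7.10]{VW96}. For each $j\ge0$, the class $\cG_r$ has a partition $\mathcal A_j$ into at most $\exp(C2^j)$ cells, and each cell $A$ has an envelope $w_A$ with
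\begin{equation}\label{eq:brackets}
|g-g'|\le w_A\quad\text{for all } g,g'\in A .
\end{equation}
For $r=1$, $w_A$ is the indicator of a subset of the cube of volume at most $2^{-j}$. For $r=2$, it is $2^{-j/2}$ times the indicator of the cube.

So every $g$ can be approximated within $2^{-j/r}$ in $L^r$ at level $j$. Proposition~\ref{prop:embedding} implies that no single $g$ needs an error of this size at many levels.

\begin{lemma}\label{lemma:nets}
For each $j\ge0$ there is a map $\pi_j:\cG_r\to\cG_r$ that takes at most $\exp(C2^j)$ values and sends every cell of $\mathcal A_j$ into itself, and these maps satisfy
$$
\sup_{g\in\cG_r}\ \sum_{j\ge0}\big(2^{j/r}\|g-\pi_jg\|_r\big)^2\le C .
$$
\end{lemma}

The step from~\eqref{eq:ellipsoid} to Lemma~\ref{lemma:nets} is a form of the ellipsoid theorem of \citet{Talagrand94}. We include a direct proof.

Let $\epsilon_1,\ldots,\epsilon_N$ be independent standard normal variables, independent of the sample, and put
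$$
Z(g)=\sum_{n=1}^N\epsilon_n g(X_n).
$$
Each increment $\pi_jg-\pi_{j-1}g$ gives a test statistic. We divide each statistic by its own critical value and take the maximum, as in the composite test of \citet{SGD17} and in the generic chaining. This maximum has a bounded second moment, which leads to the next result.

\begin{proposition}\label{prop:upper}
Let $d=r+2$, assume $p\le M$ on the unit cube, and put $\mu=NM$. Then
$$
\Big(\E\sup_{g\in\cG_r}Z(g)^2\Big)^{1/2}\le C\sqrt\mu\,\{\log(e+\mu)\}^{1-r/4}.
$$
\end{proposition}

Here and in Proposition~\ref{prop:lower}, $P$ may put mass outside the cube. This allows us to apply both results to small boxes after rescaling.

\subsection{A matching lower bound}
\label{subsct:lower}

Put $k=2r$ and $q(x)=\|x\|^2/2$. Let $\Phi_k$ be the class of smooth nonnegative functions with compact support in $(0,1)^k$ whose Hessian has operator norm at most one. If $\varphi\in\Phi_k$, then $q+\varphi$ is convex, $\|\nabla\varphi\|\le1/2$ and $\varphi\le1/8$. For $r=2$, put $g_\varphi=\varphi$. For $r=1$, let $g_\varphi\in\cG_1$ be the indicator of
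$$
\{(x,z):\ x\in[0,1]^2,\ (q+\varphi)(x)/2\le z\le1\}.
$$

\begin{proposition}\label{prop:lower}
Let $d=r+2$, assume $p\ge M$ on the unit cube, and put $\mu=NM$. If $\mu$ exceeds a universal constant, then
$$
\E\sup_{\varphi\in\Phi_k}Z(g_\varphi)\ge c\sqrt\mu\,(\log\mu)^{1-r/4}.
$$
\end{proposition}

The proof adds small bumps at successive scales and stops where the Hessian becomes too large. Multiscale constructions of this kind go back to \citet{Dudley82}, \citet{AKT84} and \citet{Shor86}. We remove the dependence between scales by a Gaussian comparison.

The following standard multiplier argument \citep[see][Section 2.9]{VW96} transfers both bounds to the empirical process.

\begin{lemma}\label{lemma:transfer}
Let $\cG$ be a class of functions bounded by one in absolute value, and let $\gamma>0$. Assume that $\E\sup_{\cG}|Z(g)|$ is at most $C_0\sqrt N\log^\gamma(e+N)$ for all $N\ge1$, and at least $c_0\sqrt N\log^\gamma N$ for all large $N$. Then both statements hold, with other constants, for $N\,\E\sup_\cG|P_Ng-Pg|$.
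\end{lemma}

\section{Convex sets in dimension three}
\label{sct:sets}

\subsection{Exact order of the discrepancy}

\begin{theorem}\label{thm:sets}
Let $p$ be a density on $\R^3$ that is bounded away from zero on some ball and satisfies
\begin{equation}\label{eq:tail}
\sum_{z\in\mathbb Z^3}\ \sup_{z+[0,1]^3}\sqrt p\ <\infty .
\end{equation}
There are constants $0<c_P\le C_P<\infty$ such that, for all $N\ge2$,
$$
c_P\,\frac{(\log N)^{3/4}}{\sqrt N}\ \le\ \E D_N\ \le\ C_P\,\frac{(\log N)^{3/4}}{\sqrt N}.
$$
Almost surely, $D_N$ satisfies the same bounds for all large $N$.
\end{theorem}

Both assumptions hold for every log-concave density, in particular for Gaussian laws and for uniform laws on convex bodies. The theorem improves both sides of~\eqref{eq:gap}.

\subsection{Relation to earlier results}

The exponent $3/4$ is that of the planar matching theorem of \citet{LS89}. Fourier series were applied to the upright form of that problem by \citet{CS91}, and \citet{Talagrand94} traced the exponent to the geometry of ellipsoids. Describing a convex body by its nearest points to a surrounding surface is a device of \citet{Dudley74}, who used it for approximation in the Hausdorff distance. What we need here is the integral inequality~\eqref{eq:domination}. A bound in the supremum norm would not give the Hilbert norm in~\eqref{eq:ellipsoid}.

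Theorem~\ref{thm:sets} also bears on deterministic designs. Every set of $N$ points in $[0,1]^3$ has isotropic discrepancy at least $cN^{-1/2}$ \citep{Schmidt75}. The theorem provides sets that come within a factor $C(\log N)^{3/4}$ of this bound, and shows that independent sampling does no better.

Finally, $D_N$ is itself a zero-thresholding function. Write $h_\beta=\sum_K\beta_K1_K$ for finitely supported $\beta$. The lasso criterion
$$
\tfrac12Ph_\beta^2-(P_N-P)h_\beta+\lambda\sum_K|\beta_K|
$$
is minimized at $\beta=0$ exactly when $\lambda\ge D_N$. By Theorem~\ref{thm:sets} and inequality~\eqref{eq:mcdiarmid} below, the associated goodness-of-fit test has a critical value of order $N^{-1/2}(\log N)^{3/4}$ at every fixed level.

\section{Convex functions in dimension four}
\label{sct:functions}

\subsection{Exact order of the empirical process}

In this section $P$ is uniform on $[0,1]^4$.

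\begin{theorem}\label{thm:functions}
For all $1\le L\le\infty$ and $N\ge2$,
$$
c\sqrt{\frac{\log N}N}\ \le\ \E\sup_{f\in\cF_L}|P_Nf-Pf|\ \le\ C\sqrt{\frac{\log N}N}.
$$
\end{theorem}

This is the order found by \citet{AKT84} for Lipschitz functions of two variables. The entropy integral gives only $N^{-1/2}\log N$.

\subsection{Suboptimality of least squares}

Suppose that we observe $Y_n=f_0(X_n)+\sigma\epsilon_n$ with $f_0\in\cF_L$ and $\sigma>0$. Let $\hat f$ be any measurable choice of
$$
\hat f\in\argmin_{f\in\cF_L}\sum_{n=1}^N\{Y_n-f(X_n)\}^2 .
$$
The minimax risk in squared $L^2$ loss is at most $C_\sigma N^{-1/2}$, even for $L=\infty$ \citep{HW16}.

\begin{theorem}\label{thm:lse}
For all $1\le L\le\infty$ and all $N$ larger than a constant depending only on $\sigma$,
$$
c\,\sigma\sqrt{\frac{\log N}N}\ \le\ \sup_{f_0\in\cF_L}\E\|\hat f-f_0\|_2^2\ \le\ C(1+\sigma)\sqrt{\frac{\log N}N}.
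$$
In particular, least squares does not attain the minimax rate in dimension four.
\end{theorem}

The unfavorable $f_0$ is a piecewise affine approximation of a paraboloid, an idea due to \citet{KGGS24}. Their estimates for $d\ge5$ lose powers of $\log N$. In dimension four the whole effect is a factor $\sqrt{\log N}$, so the proof needs bounds that are sharp up to constants.

\section{Discussion}
\label{sct:discussion}

With Theorem~\ref{thm:sets}, the order of the convex discrepancy of a uniform sample is known in every dimension. With Theorem~\ref{thm:lse} and the results cited in Section~\ref{sct:intro}, bounded convex least squares on a cube is rate optimal exactly when $d\le3$.

We have not shown that $\sqrt N(\log N)^{-3/4}D_N$ converges. Leading order asymptotics have recently been obtained for related planar problems \citep{AGGT26,COP26}, and it is natural to ask for them here. Our lower bound also concerns random points only. It does not decide whether well chosen points in $[0,1]^3$ can attain Schmidt's order $N^{-1/2}$.

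\appendix

\section{Proof of Proposition~\ref{prop:embedding}}

We use standard facts on proximal maps \citep{Moreau65}. The maps $\Pi_K$ and $I-\Pi_K$ are $1$-Lipschitz, and $\nabla\lambda_K=\nu_K$ outside $K$. If $\hat\beta_f(y)$ is the minimizer in~\eqref{eq:moreau}, then $\hat\beta_f$ and $\nabla u_f=I-\hat\beta_f$ are $1$-Lipschitz.

\emph{Sets.} On $\{\lambda_K\ge1\}$, the map $\nu_K$ is $I-\Pi_K$ followed by the projection on the unit ball, so it is $1$-Lipschitz there. This region contains the six planes that carry the faces of $\Gamma$.

Let $x\in K\setminus K'$ and $s=\lambda_{K'}(x)\in(0,2]$. The ray from $x$ in the direction $\nu_{K'}(x)$ meets $\Gamma$ at a point $y$. All points of this ray have the same projection on $K'$. Hence $x$ lies on the regularization path of $y$:
$$
x=\Psi(y,s):=\Pi_{K'}y+s\,\nu_{K'}(y).
$$
Since $x\in K$, we also have $\lambda_{K'}(y)=s+\|y-x\|\ge s+\lambda_K(y)$. Therefore
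$$
K\setminus K'\subset\Psi\big(\{(y,s)\in\Gamma\times(0,2]:\ s\le\lambda_{K'}(y)-\lambda_K(y)\}\big).
$$
For each face $F$ of $\Gamma$, the map $\Psi$ is $4$-Lipschitz on $F\times[0,2]$, so it multiplies volumes by at most $64$. This gives $|K\setminus K'|\le64\int_\Gamma(\lambda_{K'}-\lambda_K)_+$. Exchanging $K$ and $K'$ and adding proves the first inequality in~\eqref{eq:domination}.

\emph{Functions.} The optimality condition for~\eqref{eq:moreau} says that $\hat\beta_f(y)=x$ exactly when $y\in x+\partial\bar f(x)$. Every $x\in[0,1]^4$ has such a $y$, and $y\in[-1,2]^4$ because $\bar f$ is $1$-Lipschitz. For this $y$,
$$
u_f(y)=\tfrac12\|y-x\|^2+f(x),\qquad u_{f'}(y)\le\tfrac12\|y-x\|^2+f'(x).
$$
So for every $t>0$,
$$
\{x\in[0,1]^4:f(x)-f'(x)>t\}\subset\hat\beta_f\big(\{y\in[-1,2]^4:u_f(y)-u_{f'}(y)>t\}\big).
$$
The map $\hat\beta_f$ does not increase volume. Integrating against $2t\,dt$, exchanging $f$ and $f'$, and adding proves the second inequality.

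\emph{The ellipsoid.} Let $k=2r$. Let $u$ be $u_f$ if $r=2$, and the restriction of $\lambda_K$ to one of the six planes if $r=1$. On $[-2,3]^k$ we have $|u|\le C$ and $\|\nabla u\|\le1$, and $\nabla u$ is $1$-Lipschitz. Fix a smooth function $\chi$ that equals one on $[-1,2]^k$ and has compact support in $(-2,3)^k$. Then $\chi u$ has Sobolev $H^2$ norm at most $C$ on the torus of side $5$.

Expand $\chi u$ in the real orthonormal Fourier basis, ordered by increasing frequency. The $l$-th frequency $\omega_l$ satisfies $(1+\|\omega_l\|)^k\ge cl$, so the coefficients satisfy $\sum_l l^{4/k}\theta_l^2\le C$, where $4/k=2/r$. For $r=1$, interlace the six sequences, which changes only the constant. Dividing by a constant gives the first part of~\eqref{eq:ellipsoid}. The second part follows from~\eqref{eq:domination}, the Cauchy--Schwarz inequality and Parseval's identity.

\section{Proof of Lemma~\ref{lemma:nets}}

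For $i\ge0$, let $\theta^{(i)}$ be the block of coordinates of $\theta$ with $2^i\le l<2^{i+1}$. Given $g$, put
$$
b_i=2^{i/r}\|\theta^{(i)}(g)\|,\qquad a_j=\max\Big\{2^{-j},\ \sup_{i\ge0}2^{-|i-j|/4}b_i\Big\}.
$$
By~\eqref{eq:ellipsoid}, $\sum_ib_i^2\le1$. Hence $2^{-j}\le a_j\le1$ and
$$
\sum_ja_j^2\le\sum_j4^{-j}+\sum_{i,j}2^{-|i-j|/2}b_i^2\le C .
$$
For every $a\ge a_j$ we have $\theta(g)\in aB_j$, where
$$
B_j=\{\theta:\ \|\theta^{(i)}\|\le2^{-i/r+|i-j|/4}\text{ for all }i\ge0\}.
$$

We cover $B_j$ block by block. For $i>j$, replace the block by zero, with error at most $2^{-j/r}2^{-(i-j)/4}$. For $i\le j$, approximate it within $2^{-j/r}2^{-(j-i)}$. The block ranges over a ball of dimension $2^i$ whose radius is at most $8^{j-i}$ times this accuracy, so $(3\cdot8^{j-i})^{2^i}$ points suffice. As $\sum_{i\le j}2^i(1+j-i)\le C2^j$, we obtain a $C2^{-j/r}$-net $S_j$ of $B_j$ with at most $\exp(C2^j)$ points.

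Put $S'_j=\bigcup_{m=0}^j2^{-m}S_j$. Choosing $m$ with $a_j\le2^{-m}\le2a_j$ shows that $\theta(g)$ is within $Ca_j2^{-j/r}$ of $S'_j$. For each $A\in\mathcal A_j$ and $t\in S'_j$, fix $g_{A,t}\in A$ with
$$
\|\theta(g_{A,t})-t\|\le\inf_{g'\in A}\|\theta(g')-t\|+4^{-j}.
$$
Define $\pi_jg=g_{A,t}$, where $A$ is the cell of $g$ and $t$ is a point of $S'_j$ nearest to $\theta(g)$. This map takes at most $\exp(C2^j)$ values. By~\eqref{eq:ellipsoid},
$$
\|g-\pi_jg\|_r\le C\{2\|\theta(g)-t\|+4^{-j}\}\le Ca_j2^{-j/r},
$$
and the lemma follows from $\sum_ja_j^2\le C$.

\section{Proof of Proposition~\ref{prop:upper}}

Let $S$ be the sum of $|\epsilon_n|$ over the points $X_n$ in the unit cube. Then $\E S^2\le\mu+\mu^2$ and $|Z(g)|\le S$. This settles the case $\mu<1$, so assume $\mu\ge1$.

Let $h$ vanish outside the cube, and let $|t|\,\|h\|_\infty\le1$, where $\|h\|_\infty=\sup|h|$. Since $e^x-1\le2x$ on $[0,1]$,
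$$
\E e^{tZ(h)}=\big(Pe^{t^2h^2/2}\big)^N\le\exp(t^2\mu\|h\|_2^2).
$$
Define the critical value $\tau_j(h)=\sqrt{2^j\mu}\,\|h\|_2+2^j\|h\|_\infty$. Taking $t=\pm2^j/\tau_j(h)$ gives
$$
\Prob\{|Z(h)|>v\,\tau_j(h)\}\le2\exp\{-2^j(v-1)\},\qquad v>0.
$$

Let $J\ge0$ be the smallest integer with $2^{J/r}\ge\sqrt\mu$, and put $\pi_{-1}g=0$. With the convention $0/0=0$, form the composite statistic
$$
\Lambda=\max_{0\le j\le J}\ \max_{g\in\cG_r}\ \frac{|Z(\pi_jg-\pi_{j-1}g)|}{\tau_j(\pi_jg-\pi_{j-1}g)} .
$$
Level $j$ involves at most $\exp(C2^j)$ distinct increments. A union bound gives $\Prob(\Lambda>v)\le2\sum_j\exp\{-2^j(v-C)\}$, and so $\E\Lambda^2\le C$.

Fix $g$, and put $e_j=2^{j/r}\|g-\pi_jg\|_r$ for $j\ge0$ and $e_{-1}=1$. Then
$$
\|\pi_jg-\pi_{j-1}g\|_2^2=\|\pi_jg-\pi_{j-1}g\|_r^r\le C2^{-j}(e_j+e_{j-1})^r .
$$
The supremum norm of this increment is at most $1$ when $r=1$. By~\eqref{eq:brackets}, it is at most $C2^{-j/2}$ when $r=2$. H\"older's inequality and Lemma~\ref{lemma:nets} now yield
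$$
|Z(\pi_Jg)|\le C\Lambda\sum_{j=0}^J\big\{\sqrt\mu\,(e_j+e_{j-1})^{r/2}+2^{j/r}\big\}\le C\Lambda\sqrt\mu\,(J+1)^{1-r/4},
$$
and $J+1\le C\log(e+\mu)$.

It remains to bound
$$
\sup_g|Z(g-\pi_Jg)|\le S^*:=\max_{A\in\mathcal A_J}\sum_n|\epsilon_n|w_A(X_n).
$$
If $r=2$, then $S^*\le S/\sqrt\mu$. If $r=1$, there are at most $\exp(C\sqrt\mu)$ cells, and for each of them
$$
\E\exp\Big\{\sum_n|\epsilon_n|w_A(X_n)\Big\}\le\exp(C\mu2^{-J})\le\exp(C\sqrt\mu).
$$
Hence $\Prob(S^*>C\sqrt\mu+v)\le e^{-v}$. In both cases $\E(S^*)^2\le C\mu$, which completes the proof.

\section{Proof of Proposition~\ref{prop:lower}}

\emph{A finite family.} In this proof matrices carry the Frobenius norm. Fix a smooth, nonnegative and nonzero function $\psi$ with compact support in $(0,1)^k$, scaled so that its Hessian is bounded by one and is $1$-Lipschitz. Put
$$
J=\lfloor(\log_2\mu)/20\rfloor,\qquad a=1/(16\sqrt J).
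$$
Let $\mathcal Q$ be the family of dyadic subcubes of $[0,1]^k$ of side $2^{-j}$, for levels $1\le j\le J$. For $Q$ of level $j$ with lower corner $x_Q$, let $\psi_Q(x)=4^{-j}\psi(2^j(x-x_Q))$. For $s\in\{0,1\}^{\mathcal Q}$, put
$$
\varphi_s=a\sum_{Q\in\mathcal Q}s_Q\psi_Q .
$$

Let $H_i$ be the Hessian of the terms of level $i$. It is bounded by $a$, is $a2^i$-Lipschitz, and has mean zero on every cube of level $i$. A cube of level $l$ has diameter at most $2^{1-l}$, so $|\int\langle H_i,H_l\rangle|\le2a^22^{i-l}$ for $i<l$. Writing $H_{<j}=\sum_{i<j}H_i$, we get
\begin{equation}\label{eq:hessian}
\int\|H_{<j}\|^2\le5a^2J=5/256\qquad\text{for every $s$ and every $j\le J$.}
\end{equation}
Call a cube $Q$ of level $j$ \emph{active} if $\sup_Q\|H_{<j}\|\le1/2$. This depends only on the entries of $s$ at earlier levels. The oscillation of $H_{<j}$ on $Q$ is at most $2a\le1/8$, so $\|H_{<j}\|\ge1/4$ throughout an inactive cube. By~\eqref{eq:hessian}, at least half of the cubes of each level are active, whatever $s$ is.

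Call $s$ \emph{admissible} if $s_Q=0$ for every inactive $Q$. By induction on the level, the Hessian of $\varphi_s$ is then bounded by $1/2+a$. Thus $\varphi_s\in\Phi_k$. From now on $s$ and $s'$ are admissible, and $g_s=g_{\varphi_s}$.

\emph{Distances.} Since $k=2r$, a cube $Q$ of level $j$ has
$$
v_Q:=\|a\psi_Q\|_r^r=a^r2^{-2kj}\|\psi\|_r^r .
$$
For $s\ne s'$, let $\mathcal M$ be the family of maximal cubes $Q$ with $s_Q\ne s'_Q$, and put $V(s,s')=\sum_{Q\in\mathcal M}v_Q$. The cubes in $\mathcal M$ have disjoint interiors. On $Q\in\mathcal M$, the terms of larger cubes cancel in $\varphi_s-\varphi_{s'}$. The terms $i$ levels below $Q$ have $L^r(Q)$ norm at most $(2^{-ki}v_Q)^{1/r}=4^{-i}v_Q^{1/r}$. So the $L^r(Q)$ norm of $\varphi_s-\varphi_{s'}$ is at least $\frac23v_Q^{1/r}$. For $r=1$ we have $\|g_s-g_{s'}\|_2^2=\frac12\|\varphi_s-\varphi_{s'}\|_1$. In both cases,
$$
\|g_s-g_{s'}\|_2^2\ge V(s,s')/3 .
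$$

A sum of independent $[0,1]$-valued variables with mean $m$ falls below $m/2$ with probability at most $e^{-m/8}$. There are at most $\exp(C2^{4J})\le\exp(C\mu^{1/5})$ pairs $(s,s')$, and each has $\mu V(s,s')\ge c\mu2^{-8J}/J\ge c\mu^{3/5}/J$. For large $\mu$, the event
\begin{equation}\label{eq:event}
\sum_n(g_s-g_{s'})^2(X_n)\ge\mu V(s,s')/6\quad\text{for all }s\ne s'
\end{equation}
therefore has probability at least $1/2$.

\emph{Comparison with a tree.} Let $s|Q$ be the restriction of $s$ to $Q$ and its ancestors in $\mathcal Q$. Take independent standard normal variables $\xi_{Q,t}$, one for each cube $Q$ and each binary pattern $t$ on $Q$ and its ancestors. Put
$$
T(s)=\sum_{Q\in\mathcal Q}\sqrt{v_Q}\;\xi_{Q,s|Q}.
$$
The patterns $s|R$ and $s'|R$ differ exactly when $R$ is contained in a cube of $\mathcal M$. Hence
$$
\E\{T(s)-T(s')\}^2=2\sum_{Q\in\mathcal M}\sum_{R\subset Q}v_R\le2V(s,s')\sum_{i\ge0}2^{-ki}\le3V(s,s').
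$$
The Sudakov--Fernique inequality states that if one centered Gaussian vector has larger increment variances than another, then it has a larger expected maximum. Conditionally on a sample that satisfies~\eqref{eq:event}, the expectation of $\max_sZ(g_s)$ is thus at least $\sqrt{\mu/18}\;\E\max_sT(s)$. For any other sample it is nonnegative.

Finally, construct an admissible $s$ level by level. At an inactive cube put $s_Q=0$. At an active cube choose the value of $s_Q$ that gives the larger $\xi_{Q,s|Q}$. The two candidates are independent of all earlier levels. The selected variable has conditional mean $\pi^{-1/2}$ at an active cube and $0$ at an inactive one. It follows that
$$
\E\max_sT(s)\ge c\sum_{j=1}^J2^{kj}\,a^{r/2}2^{-kj}\ge cJ^{1-r/4},
$$
which proves the proposition.

\section{Proof of Lemma~\ref{lemma:transfer}}

Put
$$
G_N=\E\sup_\cG|Z(g)|,\qquad R_N=\E\sup_\cG\Big|\sum_{n\le N}\operatorname{sign}(\epsilon_n)g(X_n)\Big|.
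$$
Jensen's inequality shows that $R_N$ is nondecreasing and that $R_N\le\sqrt{\pi/2}\,G_N$. The symmetrization inequalities give
$$
(R_N-\sqrt N)/2\le N\,\E\sup_\cG|P_Ng-Pg|\le2R_N .
$$
This proves the upper bound.

For the lower bound, write $|\epsilon_n|=\int_0^\infty1_{\{|\epsilon_n|>t\}}\,dt$, and let $N_t$ be the number of $n$ with $|\epsilon_n|>t$. The moduli $|\epsilon_n|$ are independent of the signs and of the sample. So for every $t_0>0$,
$$
G_N\le\int_0^\infty\E R_{N_t}\,dt\le t_0R_N+2C_0\sqrt N\log^\gamma(e+N)\int_{t_0}^\infty\sqrt{\Prob(|\epsilon_1|>t)}\,dt .
$$
Fix $t_0$ so that the last term is at most $G_N/2$ for all large $N$. Then $R_N\ge G_N/(2t_0)$. The term $\sqrt N$ is negligible because $\gamma>0$.

\section{Proof of Theorem~\ref{thm:sets}}

Let $M_z$ be the supremum of $p$ on $z+[0,1]^3$. By~\eqref{eq:tail}, these numbers are bounded. A convex set meets each cube in a convex set, and the faces of the cubes have probability zero. Applying Proposition~\ref{prop:upper} with $r=1$ in each cube gives
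$$
\E\sup_K|Z(1_K)|\le C\sum_z\sqrt{NM_z}\,\log^{3/4}(e+NM_z)\le C_P\sqrt N\log^{3/4}(e+N).
$$
The left side is invariant under affine changes of coordinates. After such a change, the density is bounded away from zero on the unit cube. Proposition~\ref{prop:lower} then gives the lower bound $c_P\sqrt N\log^{3/4}N$ for large $N$. Lemma~\ref{lemma:transfer} yields the bounds on $\E D_N$ for large $N$. The finitely many other values of $N$ are covered by $1/N\le D_N\le1$.

Moving one point changes $D_N$ by at most $1/N$. By the bounded differences inequality,
\begin{equation}\label{eq:mcdiarmid}
\Prob(|D_N-\E D_N|>t)\le2e^{-2Nt^2}.
\end{equation}
Take $t=\sqrt{(\log N)/N}$, which is $o(\E D_N)$. The Borel--Cantelli lemma gives $D_N/\E D_N\to1$ almost surely, and the last claim follows after adjusting the constants.

\section{Proof of Theorem~\ref{thm:functions}}

For a box $R\subset[0,1]^4$ with sides parallel to the axes, let $W(R)$ be the supremum of $|Z(f1_R)|$ over the convex functions $f:R\to[-1,1]$. We claim that
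\begin{equation}\label{eq:box}
\E W(R)^2\le C\,|R|\,N\log(e+N).
\end{equation}
Split $(0,1)$ into the intervals $[2^{-i-1},2^{-i}]$, $i\ge1$, and their mirror images about $1/2$. Split each side of $R$ in the same proportions. The resulting boxes $R'$ cover the interior of $R$ and satisfy $\sum_{R'}\sqrt{|R'|}\le C\sqrt{|R|}$.

A convex function of one variable with values in $[-1,1]$ has slope at most $2/t$ in absolute value at distance $t$ from the ends of its interval. So when $R'$ is mapped affinely onto the unit cube, $f$ becomes $2$-Lipschitz in each coordinate, and $f/4$ becomes a member of $\cF_1$. The transformed sample has density $|R'|$ on the unit cube. Proposition~\ref{prop:upper} with $r=2$ and Minkowski's inequality prove~\eqref{eq:box}.

Taking $R=[0,1]^4$ bounds $\E\sup_{\cF_\infty}|Z(f)|$ from above. For the lower bound, note that $(q+\varphi)/4\in\cF_1$ for all $\varphi\in\Phi_4$, and that $\E Z(q)=0$. Proposition~\ref{prop:lower} gives $\E\sup_{\cF_1}Z(f)\ge c\sqrt{N\log N}$ for large $N$. Apply Lemma~\ref{lemma:transfer} to $\cF_1$ and to $\cF_\infty$, and use $\cF_1\subset\cF_L\subset\cF_\infty$. For the remaining values of $N$, a coordinate function shows that the expectation is positive.

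\section{Proof of Theorem~\ref{thm:lse}}

Put $\rho=\sqrt{N\log N}$ and $W=W([0,1]^4)$, so that $\E W^2\le C\rho^2$ by~\eqref{eq:box}. The estimator maximizes over $\cF_L$ the decrease in the residual sum of squares,
$$
\Delta(f)=2\sigma Z(f-f_0)-NP_N(f-f_0)^2 .
$$
In particular $0\le\Delta(\hat f)\le4\sigma W$.

\emph{Upper bound.} From $\Delta(\hat f)\ge0$,
$$
N\|\hat f-f_0\|_2^2\le4\sigma W+N\sup_{f\in\cF_L}|(P_N-P)(f-f_0)^2| .
$$
The function $t\mapsto t^2$ is $4$-Lipschitz on $[-2,2]$ and vanishes at zero. By the contraction principle \citep[Theorem 4.12]{LT91}, composing with it multiplies a Rademacher average by at most $8$. After symmetrization, the last term therefore has expectation at most $C\,\E W\le C\rho$.

\emph{Choice of $f_0$.} Let $\kappa>0$ be a constant to be chosen. Define $h$ by $1/h=\lceil(N/(\kappa\rho))^{1/4}\rceil$. For large $N$,
$$
\sqrt N\le\kappa\rho/16\le Nh^4\le\kappa\rho .
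$$
Divide $[0,1]^4$ into $h^{-4}$ cubes $Q$ of side $h$, with lower corners $x_Q$. Let $\ell$ be the piecewise linear interpolant of $t^2/2$ at the multiples of $h$, and put $f_0(x)=\frac14\sum_{i=1}^4\ell(x_i)$. Then $f_0\in\cF_1$, $f_0$ is affine on each $Q$, and $|f_0-q/4|\le h^2/8$.

\emph{The decrease is large on average.} For any choice of $\varphi_Q\in\Phi_4$, the function
$$
f(x)=\tfrac14\Big\{q(x)+h^2\sum_Q\varphi_Q\big((x-x_Q)/h\big)\Big\}
$$
belongs to $\cF_1$ and satisfies $|f-f_0|\le h^2$. The $\varphi_Q$ can be optimized separately. Apply Proposition~\ref{prop:lower} in each rescaled cube, with $\mu=Nh^4\ge\sqrt N$. The expected supremum of $Z(f-f_0)$ over these functions is at least
$$
c\,h^{-4}h^2\sqrt{Nh^4\log(Nh^4)}\ge c_1\rho ,
$$
where $c_1>0$ is universal. With $\kappa=c_1\sigma$, we obtain
\begin{equation}\label{eq:global}
\E\Delta(\hat f)\ge2\sigma c_1\rho-Nh^4\ge\sigma c_1\rho .
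\end{equation}

\emph{The decrease is small near $f_0$.} We need one fact about convex functions. If $v$ is convex on a cube and $0<\delta<1/2$, then on the concentric cube scaled by $1-2\delta$, $|v|$ is at most $C_\delta$ times the root mean square of $v$ on the whole cube. To see this, take a small cube centered at $x$ of relative side $2\delta$. Jensen's inequality bounds $v(x)$ above by the average of $v$ on the small cube. Averaging $v(x)\ge2v((x+y)/2)-v(y)$ over $y$ in the small cube bounds it below. The Cauchy--Schwarz inequality controls each of these averages.

For $0<\eta\le1$, let $\mathcal B=\{f\in\cF_\infty:\|f-f_0\|_2\le\eta h^2\}$. Take $f\in\mathcal B$, put $g=(f-f_0)/h^2$, and let $t_Q$ be the root mean square of $g$ on $Q$. Then $\sum_Qt_Q^2\le\eta^2h^{-4}$.

Call $Q$ interior if it does not touch the boundary of $[0,1]^4$. For such a cube, let $Q^\circ$ and $Q^*$ be the concentric cubes of sides $(1-2\delta)h$ and $3h$. Let $t_Q^*$ be the root mean square of $g$ on $Q^*$. Summing over the interior cubes gives $\sum_Q(t_Q^*)^2\le h^{-4}$. Since $g$ is convex on $Q$,
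$$
|g|\le C_\delta t_Q\quad\text{on }Q^\circ .
$$
Let $A_Q$ be the affine function that equals $f_0$ on $Q$. On $Q^*$ we have $|f_0-A_Q|\le Ch^2$. The function $(f-A_Q)/h^2$ is convex on $Q^*$ and equals $g$ on $Q$. Hence
$$
|g|\le C(1+t_Q^*)\quad\text{on }Q .
$$

The set $Q\setminus Q^\circ$ splits into eight boxes of volume at most $\delta h^4$. Let $W'_Q$ be the sum of $W(R)$ over these boxes. The union of the cubes that are not interior splits into eight boxes of volume at most $h$. Let $W''$ be the corresponding sum. With sums over interior cubes, the Cauchy--Schwarz inequality gives
\begin{align*}
Z(f-f_0)&\le2W''+h^2\sum_Q\big\{C_\delta t_QW(Q^\circ)+C(1+t_Q^*)W'_Q\big\}\\
&\le2W''+C_\delta\eta\Big(\sum_QW(Q^\circ)^2\Big)^{1/2}+C\Big(\sum_Q(W'_Q)^2\Big)^{1/2}.
\end{align*}
The last expression does not depend on $f$. By~\eqref{eq:box},
$$
\E\sup_{f\in\mathcal B}Z(f-f_0)\le(C\sqrt h+C_\delta\eta+C\sqrt\delta)\,\rho .
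$$
Choose first $\delta$ and then $\eta$, both universal, so that this is at most $c_1\rho/4$ for large $N$.

\emph{Conclusion.} The last supremum is nonnegative because $f_0\in\mathcal B$. So the event $\{\hat f\in\mathcal B\}$ contributes at most $\sigma c_1\rho/2$ to $\E\Delta(\hat f)$. By~\eqref{eq:global},
$$
\sigma c_1\rho/2\le\E\big[\Delta(\hat f)1_{\{\hat f\notin\mathcal B\}}\big]\le4\sigma(\E W^2)^{1/2}\,\Prob(\hat f\notin\mathcal B)^{1/2}.
$$
Thus $\Prob(\hat f\notin\mathcal B)\ge c$, and
$$
\E\|\hat f-f_0\|_2^2\ge c\,\eta^2h^4\ge c\,\sigma\sqrt{(\log N)/N}.
$$

\end{document}
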